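\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem*{corollary}{Corollary}
\newtheorem*{proposition}{Proposition}
\newtheorem*{thmBu}{Theorem (Bugeaud)}
\newtheorem{tool}{Theorem}
\renewcommand{\thetool}{\Alph{tool}}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\C}{\mathbf C}
\newcommand{\ba}{\mathbf a}
\newcommand{\be}{\mathbf e}
\newcommand{\cK}{\mathcal K}
\newcommand{\cD}{\mathcal D}
\newcommand{\fm}{\mathfrak m}
\newcommand{\dd}{\mathrm d}
\DeclareMathOperator{\ord}{ord}

\title{Stammering continued fractions at a single scale}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

The partial quotients of a real algebraic number of degree at least three are
expected to behave like those of almost every real number. Even their
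unboundedness is open. What can be proved is that their sequence is not too
repetitive. Adamczewski and Bugeaud \cite{AB} established the transcendence of
wide classes of \emph{stammering} continued fractions, in which long blocks
occur twice near the beginning. Bugeaud \cite{Bu} then showed that, under a
growth condition, it suffices that a repeated block fill a fixed proportion of
infinitely many prefixes. He deduced that the number $p(n)$ of distinct blocks
of $n$ consecutive partial quotients of an algebraic number of degree at least
three satisfies $p(n)/n\to\infty$. Recently, Stephan \cite{St1,St2} proved
that, for every $\eta<1/2$, one has $p(n)>n(\log n)^\eta$ for infinitely many
$n$.

These results come from the Schmidt Subspace Theorem and inherit two of its
limitations. They exclude nothing at a prescribed scale. Moreover, when the
repeated block fills only a small proportion $\varepsilon$ of the prefix, they
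need repetitions at about $\varepsilon^{-2}$ different scales.

We prove here an effective statement which involves one scale only. Informally,
the expansion of an algebraic number of degree at least three cannot be
assembled for long from blocks of size $m$ with only $o((\log m)^{1/4})$ local
patterns. This yields a transcendence criterion in which the number of patterns
may tend to infinity, along a sequence of scales as sparse as one wishes.
Bugeaud's criterion is the case where this number is bounded. It also yields an
effective lower bound for $p(n)$ at \emph{every} length $n$. The new part of
the argument uses neither Roth's theorem nor the Subspace Theorem.

The criteria are stated in Section 2, and their application to complexity in
Section 3. Sections 4 and 5 contain the proofs.

\section{Transcendence criteria for continued fractions with few patterns}

Let $\ba=a_1a_2\ldots$ be an infinite word over the positive integers. We put
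$\alpha=[0;a_1,a_2,\ldots]$ and denote by $q_\ell$ the denominator of its
$\ell$-th convergent. For a finite word $W$, we write $|W|$ for its length and
$K(W)$ for its continuant, that is, the denominator of $[0;W]$. The empty word
has continuant $1$. Recall that
\[
K(U)K(V)\le K(UV)\le 2K(U)K(V),\qquad K(W)\ge 2^{(|W|-1)/2}.
\]
The following result \cite[Theorem 3.1]{Bu} contains Theorem 2 of \cite{AB} and
the second assertion of Theorem 1 of \cite{AB}.

\begin{thmBu}
Assume that $\ba$ is not eventually periodic and that $(q_\ell^{1/\ell})$ is
bounded. If $\ba$ has prefixes $W_nU_nV_nU_n$ such that $|U_n|\to\infty$ and
$|W_nV_n|/|U_n|$ is bounded, then $\alpha$ is transcendental.
\end{thmBu}

A decomposition $W_0W_1\cdots W_T$ of a word into non-empty words is called a
\emph{$k$-factorization} if there are at most $k$ distinct triples
$(W_t,W_{t+1},W_{t+2})$. We say that $\ba$ satisfies Condition $(\diamond)$ if
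it is not eventually periodic and if there are a real number $C$ and positive
integers $m_n$, $k_n$ and $T_n\ge k_n+2$, with $m_n\to\infty$, such that:
\begin{itemize}
\item[(i)] for every $n$, some prefix of $\ba$ has a $k_n$-factorization into
$T_n+1$ words $W$, each satisfying $|W|\ge m_n$ and $K(W)\le C^{m_n}$;
\item[(ii)] $k_n^4=o(\log m_n)$;
\item[(iii)] $k_n^4=O(\log\log T_n)$.
\end{itemize}

\begin{theorem}
Let $\ba$ satisfy Condition $(\diamond)$. If the sequence $(k_n)$ is unbounded,
or if the sequence $(q_\ell^{1/\ell})$ is bounded, then $\alpha$ is
transcendental.
\end{theorem}

For bounded $(k_n)$, conditions (ii) and (iii) are void and we recover
Bugeaud's theorem. Indeed, if a prefix $WUVU$ is given and $U$ is cut into four
nearly equal parts, then
\[
WU_1\cdot U_2\cdot U_3\cdot U_4\cdot VU_1\cdot U_2\cdot U_3\cdot U_4
\]
is a $5$-factorization with $T=7$. For this case we rely on \cite{Bu}. The case
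of unbounded $(k_n)$ is new. It follows from our main result, which concerns a
single finite prefix.

\begin{theorem}
There is an effectively computable absolute constant $c$ with the following
property. Let $\alpha$ be algebraic of degree $d\ge3$ and na\"\i ve height $H$.
Let $X\ge2$ be real and $k,\lambda\ge1$ be integers. Assume that a prefix of
$\ba$ has a $k$-factorization $W_0\cdots W_T$ with
$X\le K(W_t)\le X^\lambda$ for $0\le t\le T$. Then
\[
\log T\le (d\lambda)^{ck^3}\qquad\text{or}\qquad
\log X\le (d\lambda)^{ck^4}\log 3H .
\]
\end{theorem}

The following random word on $\{1,2\}$ shows that Theorem 1 is strictly
stronger than Bugeaud's theorem. At stage $n\ge2$, take any
$m_n\ge\exp(n^{25})$ which is at least twice the length of the prefix already
built. Complete this prefix by independent random letters into a word $W_0$ of
length $m_n$. Draw $n^2$ random words of length $m_n$, and select
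$W_1,\ldots,W_{T_n}$ independently among them, where
$T_n=\lceil\exp\exp(n^{24})\rceil$. Then (i)--(iii) hold with $k_n=n^6+1$.

Fix an integer $R$. By the Borel--Cantelli lemma, almost surely the following
holds for all large $n$. The first $10R$ selections are distinct; no drawn word
occurs in $W_0\cdots W_{T_n}$ except where it was selected; and no string of
$j\ge8$ selections occurs twice among the first $2Rj$. Consider a repeated
block of length $\ell$ whose second occurrence ends before position $R\ell$.
This occurrence cannot lie in $W_1\cdots W_{T_n}$ with $\ell\ge10m_n$. If it
lies there with $\ell<10m_n$, or in a random completion, then its letters are
independent, and the probability of such a repetition is at most
$(R\ell)^22^{-\ell}$. Any long repetition is reduced to these cases by
shortening it by a bounded factor. Hence, almost surely, $\ba$ has no prefixes
as in Bugeaud's theorem, and in particular it is not eventually periodic.

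\section{Applications to the complexity of algebraic continued fractions}

Let $p(n)$ be the number of distinct factors of length $n$ of $\ba$. It is
infinite if $\ba$ is unbounded. Let $E(n)$ be the largest integer $e$ such that
$\ba$ has a non-empty factor $U^e$ of length at most $n$.

\begin{theorem}
Let $\alpha$ be algebraic of degree $d\ge3$ and height $H$, with partial
quotients at most $M$. There is an effectively computable $c=c(d,H,M)>0$ such
that
\[
p(n)\ge c\,n\left(\frac{\log n}{\log 2E(n)}\right)^{1/4}
\qquad\text{for every } n\ge1 .
\]
\end{theorem}

\begin{corollary}
If $\ba$ does not contain arbitrarily high powers and if
\[
\liminf_{n\to\infty}\frac{p(n)}{n(\log n)^{1/4}}=0,
\]
then $\alpha$ is transcendental.
\end{corollary}

As Bugeaud points out in \cite[Section 6]{Bu}, a bound valid for infinitely
many $n$ does not control the lower limit of $p(n)/n$. To our knowledge, no
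explicit rate valid for all large $n$ was known, even for words without high
powers, and even ineffectively.

Our results fall short of what one would like in two respects. First, we cannot
remove $E(n)$ from Theorem 3. Long runs with a short period may have very many
different lengths while contributing little to $p(n)$, and they prevent a
factorization with few patterns. The exponent $1/4$ is also smaller than the
one known for infinitely many $n$. Second, for bounded $(k_n)$, Theorem 1
remains ineffective and keeps its growth condition.

\section{Proofs of Theorems 1 and 2}

We first outline the proof of Theorem 2. The factorization gives a rational
point $A$, in a space of dimension about $k$, at which a certain continued
fraction $\Phi$ is extremely close to $\alpha$. We place $A$ on varieties $Z$
of small height and of decreasing dimension. The new equations come from an
auxiliary polynomial, as in the theory of $G$-functions at points near the
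origin \cite{Bo}. The difficulty is that $\Phi-\alpha$ may vanish on $Z$ to a
very high order. We bound this order by means of a Riccati equation, in the
spirit of Osgood's work on function fields \cite{Os}. The bound is exponential
in the degree of $Z$. However, integrating the differential of $\Phi$ along $Z$
shows that the order affects only the height of the new equation, and only
through its logarithm.

All constants implied by $O(\cdot)$ in bounds for degrees and heights are
absolute and effectively computable.

\subsection{Auxiliary results}

We quote three theorems. The first is the arithmetic B\'ezout inequality
\cite[Section 2.2]{KPS}. Algebraic subsets of $\C^N$ defined over $\Q$ have a
degree and a non-negative height $h$, both additive over components. One has
$h(\C^N)=O(N^2)$, and the height of a finite set is at least the logarithmic
Weil height of each of its points.

\begin{tool}
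Let $V\subset\C^N$ be equidimensional. Let $V'$ be cut out in $V$ by integer
polynomials of degree at most $D$ with coefficients of modulus at most
$\exp(h)$. Then $\deg V'\le D^N\deg V$ and
$h(V')\le D^N\bigl(h(V)+N(h+\log(N+1))\deg V\bigr)$.
\end{tool}

The second is a standard form of the Lipman--Sathaye theorem \cite{LS}. Its
deduction in \cite[Remark 1.5]{SS} does not depend on the characteristic.

\begin{tool}
Let $Z\subset\C^N$ be irreducible of codimension $s$. Let $J$ be an $s\times s$
minor of the Jacobian matrix of $s$ polynomials vanishing on $Z$. Then $J$
multiplies the integral closure of $\C[Z]$ into $\C[Z]$. Hence the same holds
for the local rings of $Z$.
\end{tool}

The third is a case of real quantifier elimination \cite[Theorem 14.16]{BPR}.

\begin{tool}
Let a subset of $\mathbf R^n$ be defined by sign conditions on integer
polynomials of degree at most $D\ge2$ with coefficients of modulus at most
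$\exp(h)$, where $h\ge1$. Its projection on a coordinate axis is defined by
sign conditions on integer polynomials with coefficients of modulus at most
$\exp(D^{O(n)}h)$.
\end{tool}

\begin{lemma}
Let $D\ge2$ and $h\ge1$. Let $Z\subset\C^N$ be a $\Q$-irreducible component of
the zero set of integer polynomials of degree at most $D$ with coefficients of
modulus at most $\exp(h)$. Let $r$ be its dimension and $I\subset\Q[x]$ its
ideal.
\begin{itemize}
\item[(a)] If $R\in\Q[x]\setminus I$ has degree at most $m$, then $R(z)\ne0$
for some algebraic point $z\in Z$ of logarithmic height at most
$D^{O(N)}(h+\log m)$.
\item[(b)] There are $N-r$ elements of $I$ of degree at most $ND$ whose
Jacobian matrix has a maximal minor outside $I$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By Theorem A, $\deg Z\le D^N$ and $h(Z)\le D^{O(N)}h$. In the projective
closure $\overline Z$, let $\Sigma$ be the union of the part at infinity and of
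the zeros of $R$. It has dimension less than $r$ and degree at most $(m+1)D^N$.
A given point lies on at most $N$ of the hyperplanes with coefficients
$(1,t,\ldots,t^N)$. We can therefore choose successively $r$ such hyperplanes,
with integers $0\le t\le N(m+1)D^N$, whose intersection misses $\Sigma$. This
intersection meets $\overline Z$ in a non-empty set, which is affine and hence
finite. Theorem A bounds its height.

(b) We may assume $r<N$. Let $\mathfrak a$ be the ideal sheaf on $\mathbf P^N$
generated by the given polynomials, homogenized to degree $D$. Let
$\gamma\le N$ be its log canonical threshold at the generic points of $Z$,
which are conjugate. At these points the multiplier ideal
$\mathcal J=\mathcal J(\mathfrak a^\gamma)$ is the reduced ideal of $Z$.
Nadel's vanishing theorem \cite[Section 9.4]{La} states that
$H^i(\mathcal J(m))=0$ for $i>0$ and $m+N+1>\gamma D$. Thus $\mathcal J$ is
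$ND$-regular, and $\mathcal J(ND)$ is generated by its global sections. Hence
the elements of $I$ of degree at most $ND$ generate $I$ generically along $Z$.
\end{proof}

\begin{lemma}
In Theorem B, let the polynomials have degree at most $D$. If a rational
function $\omega$ is bounded by a constant times $(1+\|x\|)^m$ on a dense
Zariski open subset of $Z$, then $J\omega$ is the restriction of a polynomial
of degree at most $m+ND$.
\end{lemma}

\begin{proof}
On the affine cone over $\overline Z$, the function
$x_\infty^m\,\omega(x/x_\infty)$ is locally bounded, hence integral. Apply
Theorem B to this cone and to the homogenized polynomials. The product obtained
is homogeneous of degree at most $m+ND$.
\end{proof}

\subsection{A continued fraction in few variables}

Keep the hypotheses of Theorem 2, with $T\ge3$. Put
$\alpha_t=[0;W_0\cdots W_t]$ and $K_t=K(W_0\cdots W_t)$. Consider the integer
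vectors $\be_{-1}=(1,0)$ and $\be_t=(K_t\alpha_t,K_t)$, and write
$[s,t]=\det(\be_s,\be_t)$. Then $[-1,t]=K_t$. For $0\le s<t$, the integer
$|[s,t]|$ is the continuant of $W_{s+1}\cdots W_t$ deprived of its first
letter.

Set $\mu_{-1}=1$, $\mu_0=K_0$ and $\mu_t=\mu_{t-1}[t-2,t]/[t-2,t-1]$. The
identity $[t-2,t-1]\be_t=[t-2,t]\be_{t-1}-[t-1,t]\be_{t-2}$ becomes
\[
\frac{\be_t}{\mu_t}=\frac{\be_{t-1}}{\mu_{t-1}}
+\theta_t\frac{\be_{t-2}}{\mu_{t-2}},\qquad
\theta_1=\alpha_1-\alpha_0,\qquad
\theta_t=-\frac{[t-1,t]\,[t-3,t-2]}{[t-2,t]\,[t-3,t-1]}\quad(t\ge2).
\]
We have $|\theta_t|\le1/K(W_{t-1})$. For $t\ge3$, the number $\theta_t$ depends
only on $(W_{t-2},W_{t-1},W_t)$.

Introduce variables $x=(x_0,\ldots,x_{N-1})$, where $N\le k+3$. Attach $x_1$ to
$t=1$, attach $x_2$ to $t=2$, and attach one further variable to each of the
above triples. Let $w_t$ be the variable thus attached to $t$, and put
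$\pi_t=w_1\cdots w_t$. Let $A\in\Q^N$ be the point where $x_0=\alpha_0$ and
$w_t=\theta_t$. Its coordinates have denominators at most $X^{6\lambda}$, and
\begin{equation}\label{size}
|x_0(A)-\alpha|\le X^{-2},\qquad
X^{-6\lambda}\le|x_i(A)|\le X^{-1}\quad(i\ge1).
\end{equation}

Define polynomials by $(P_{-1},Q_{-1})=(1,0)$, $(P_0,Q_0)=(x_0,1)$ and
\[
(P_t,Q_t)=(P_{t-1},Q_{t-1})+w_t(P_{t-2},Q_{t-2}).
\]
Their values at $A$ are given by $\be_t/\mu_t$. Put
\[
M_t(Y)=\frac{P_t+YP_{t-1}}{Q_t+YQ_{t-1}},\qquad \beta_t=M_t(0).
\]
Then $\beta_t(A)=\alpha_t$, and
\[
M_t(Y)=M_{t-1}\Bigl(\frac{w_t}{1+Y}\Bigr),\qquad
M_t'(Y)=\frac{(-1)^t\pi_t}{(Q_t+YQ_{t-1})^2}.
\]

Call a derivation $\partial$ of $\Z[x]$ \emph{logarithmic of degree $g$}, where
$g\ge2$, if $\partial x_0$ and the $\partial x_i/x_i$ for $i\ge1$ are integer
polynomials of degree at most $g$. Letting $\partial$ act on the coefficients
of $M_t$, we put
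\[
\Omega_t(Y)=\frac{(\partial M_t)(Y)}{M_t'(Y)},\qquad
\omega_t=\Omega_t(0)=(-1)^t\frac{Q_t^2\,\partial\beta_t}{\pi_t}.
\]
For every function $\eta$, the chain rule gives
\begin{equation}\label{ric}
\partial\bigl(M_t(\eta)\bigr)
=M_t'(\eta)\bigl(\partial\eta+\Omega_t(\eta)\bigr).
\end{equation}
We have $\Omega_0=\partial x_0$ and
\begin{equation}\label{rec}
\Omega_t(Y)=-\frac{(1+Y)^2}{w_t}\,\Omega_{t-1}\Bigl(\frac{w_t}{1+Y}\Bigr)
-\frac{\partial w_t}{w_t}(1+Y).
\end{equation}
Thus $\Omega_t$ is a polynomial of degree at most two in $Y$. Reading off from
\eqref{rec} its leading coefficient and its value at $-1$, we get
\begin{equation}\label{three}
\Omega_t(Y)=\omega_t(1+Y)-\frac{\omega_{t-1}}{w_t}Y(1+Y)
-\frac{w_t\,\omega_{t-2}}{w_{t-1}}Y\qquad(t\ge2).
\end{equation}

The point of the next lemma is that its bound does not depend on $t$.

\begin{lemma}
For $2\le t\le T$, the denominator of $\omega_t(A)$ is at most
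$X^{8\lambda Ng}$.
\end{lemma}

\begin{proof}
Regard for a moment $w_1,\ldots,w_t$ as independent. Then
$w_s\,\partial\beta_t/\partial w_s$ is the value of $YM_{s-1}'(Y)$ at
$Y=M_{s-1}^{-1}(\beta_t)$. It equals $\beta_t-\beta_0$ if $s=1$, and
$(\beta_t-\beta_{s-1})(\beta_t-\beta_{s-2})/(\beta_{s-1}-\beta_{s-2})$
otherwise. In both cases, $K_t^2$ times its value at $A$ is
\[
\pm\frac{[s-1,t]\,[s-2,t]}{[s-2,s-1]}.
\]
The integers $|[s-2,s-1]|$ take at most $N$ values, all at most $X^\lambda$.
Hence the denominator of $K_t^2\,\partial\beta_t(A)$ is at most
$X^{\lambda N+6\lambda Ng}$. Finally $Q_t(A)=K_t/\mu_t$ and
$\pi_t(A)=\pm[t-1,t]/(\mu_t\mu_{t-1})$, so that
\[
\omega_t(A)=\pm K_t^2\,\partial\beta_t(A)\,
\frac{[t-2,t-1]}{[t-2,t]\,[t-1,t]} .
\]
The last denominator is at most $X^{4\lambda}$.
\end{proof}

\subsection{The descent}

Put $\Lambda=(d\lambda)^N$.

\begin{proposition}
There is an effectively computable absolute constant $c_0$ with the following
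property. Let $D\ge\Lambda$ and $h\ge\log3H$, and let $Z$ be as in Lemma 1,
with $A\in Z$. Assume that $\log T\ge D^{c_0N}$ and $\log X\ge D^{c_0N}h$. Then
some integer polynomial of degree at most $\Lambda^{c_0}D$, with coefficients
of modulus at most $\exp(D^{c_0N}h)$, vanishes at $A$ but not on $Z$.
\end{proposition}

\begin{proof}
Call a positive integer \emph{moderate} if it is at most $\Lambda^{O(1)}D$.
Call a polynomial over $\Q$ \emph{moderate} if its degree is moderate and if
its coefficients have a common denominator and numerators of modulus at most
$\exp(D^{O(N)}h)$. There are $D^{O(N)}$ monomials of moderate degree in $O(N)$
variables. Only finitely many implied constants occur below, and $c_0$ is chosen
after all of them. In particular, every quantity $\exp(D^{O(N)}h)$ that we meet
is less than $X$.

We argue by contradiction and assume:
\begin{center}
(H)\quad every moderate polynomial vanishing at $A$ belongs to $I$.
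\end{center}
Thus, if $R\in\Z[x]\setminus I$ is moderate, of degree at most $B$ in each
variable, then
\begin{equation}\label{liou}
|R(A)|\ge X^{-6\lambda NB}.
\end{equation}

We often use the following principle, which we call (L). Consider a linear
system in $D^{O(N)}$ unknowns $c_\nu$, made of identities
$\sum c_\nu G_\nu=G_0$ on $Z$ with moderate $G_\nu$ and $G_0$. By Lemma 1(a),
it is equivalent to the system obtained by evaluating at all algebraic points
of $Z$ of logarithmic height at most $D^{O(N)}h$. Both solution sets are
defined over $\Q$. Extract independent equations and apply Cramer's rule. We
see that, if the system has a complex solution, then it has a rational solution
of logarithmic height at most $D^{O(N)}h$. If it is homogeneous, then it has a
basis of such solutions.

\medskip\noindent\emph{Step 1. Vector fields on $Z$.}
If $r=0$, then (L) gives a non-zero moderate polynomial $c+c'x_1$ vanishing at
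$A$, contrary to \eqref{size}. So $r\ge1$. By Lemma 1(b) and (L), there are
moderate integer polynomials $\varphi_1,\ldots,\varphi_{N-r}\in I$, of degree
at most $ND$, with a maximal Jacobian minor $J\notin I$. (If $r=N$, take
$J=1$.) By (H), $J(A)\ne0$. Thus $A$ is a smooth rational point of $Z$, and $Z$
is irreducible over $\C$.

Let $y_1,\ldots,y_r$ be the coordinates not used in forming the minor, and put
$\Theta=Jx_1\cdots x_{N-1}$. Cramer's rule gives derivations
$\partial_1,\ldots,\partial_r$, logarithmic of degree $g=2N^2D$, such that
$\partial_j\varphi_i=0$ and $\partial_jy_l=\delta_{jl}\Theta$. They preserve
$I$, and on $Z$ we have
\begin{equation}\label{diff}
\Theta\,\dd F=\sum_j\partial_jF\,\dd y_j .
\end{equation}
We write $\Omega_{j,t}$ and $\omega_{j,t}$ for the objects attached to
$\partial_j$.

\medskip\noindent\emph{Step 2. The auxiliary polynomial.}
Let $f$ be the minimal polynomial of $\alpha$ over $\Z$. Put $\ell_0=f(x_0)$
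and $\ell_i=x_i$ for $i\ge1$, so that $0<|\ell_i(A)|\le1/X$ for all $i$. The
zeros of the ideal $\fm=(\ell_0,\ldots,\ell_{N-1})$ are the point
$o=(\alpha,0,\ldots,0)$ and its conjugates. Put
\[
L=\binom{20d\lambda N+N}{N}=\Lambda^{O(1)}.
\]

\begin{claim}
Let $G$ be a moderate polynomial, $B$ a moderate integer, and $m=20\lambda NB$.
There is a non-zero moderate $S=\sum_{i=0}^LS_i(x)Y^i\in\Z[x,Y]$ such that each
non-zero $S_i$ lies outside $I$ and has degree less than $B$ in each variable,
and
\[
\bigl|\partial_j^{\,i}\bigl(S(x,G)\bigr)(A)\bigr|\le X^{1+i-m}
\qquad(0\le i\le L,\ 1\le j\le r).
\]
\end{claim}

The polynomials $x_0^i\ell^\nu$, with $0\le i<d$ and $\nu\in\Z_{\ge0}^N$, form
a basis of $\Q[x]$. Those with $|\nu|\ge m$ span $\fm^m$, and the others have
degree less than $dm$. Split accordingly $S(x,G)=R+R'$, with $R'\in\fm^m$. We
require that $R\in I$.

Fix a monomial order compatible with the degree. Let $\mathcal S$ be the set of
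monomials which are not leading monomials of elements of $I$. It is a basis of
$\Q[x]/I$, and it is stable under taking divisors. Let $\sigma$ be the number
of its elements of degree less than $B$ in each variable, and take the $S_i$ in
their span. This gives $(L+1)\sigma$ unknowns. The number of independent
conditions is at most the number of $x^\nu\in\mathcal S$ with $|\nu|<dm$. Write
$\nu=B\nu'+\nu''$ with $0\le\nu''_i<B$. Then $x^{\nu''}\in\mathcal S$ and
$|\nu'|<20d\lambda N$, so there are at most $L\sigma$ conditions. By (L) there
is a non-zero moderate solution. Now $\partial_j^{\,i}R$ vanishes at $A$, and
$\partial_j^{\,i}R'$ is a moderate element of $\fm^{m-i}$. This proves Claim 1.

\begin{claim}
If $G$ and $B_0$ are moderate and $|G(A)|\le X^{-20\lambda NLB_0}$, then
$|\partial_jG(A)|<X^{-B_0}$ for every $j$.
\end{claim}

Apply Claim 1 with $B=LB_0$, and let $i$ be the least index with $S_i\ne0$.
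Then $\partial_j^{\,i}(S(x,G))-i!\,S_i(\partial_jG)^i$ is the product of $G$ by
a moderate polynomial. If $|\partial_jG(A)|\ge X^{-B_0}$, then \eqref{liou}
gives $X^{-7\lambda NB}\le X^{1-m}+X^{1+L-m}$, which is false. This proves
Claim 2.

\medskip\noindent\emph{Step 3. Moving from $A$ to $o$.}
The next claim is an effective version of an argument of Milnor \cite{Mi}. Put
$u_i=\ell_i^{7\lambda}/x_1$ for $0\le i<N$.

\begin{claim}
Let $b\in\Z[x]\setminus I$ be a moderate multiple of $\Theta$, and let
$B_0=6\lambda N\deg b+1$. There is a set $\cK\subset Z\cap\{b\ne0\}$ containing
$A$, whose closure is compact and equal to $\cK\cup\{o\}$, such that:
\begin{itemize}
\item[(a)] on $\cK$ we have $|x_0|\le2$, $|x_i|\le1/X$ for $i\ge1$,
$|u_i|\le1$ for $i\ge0$, and $|b|\ge|x_1|^{B_0}$;
\item[(b)] from every $x\in\cK$ starts a smooth path in $\cK$ whose initial
velocity $\xi$ satisfies $\|\xi\|\le1$ and $\operatorname{Re}(\xi_i/x_i)\le-1$
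for $i\ge1$.
\end{itemize}
In particular, $o\in Z$.
\end{claim}

Let $\mathcal V$ consist of the functions $x_i$ $(i\ge1)$, $u_i$ $(i\ge0)$ and
$x_1^{B_0}/b$. By \eqref{size} and \eqref{liou}, we have $0<|v(A)|\le1/X$ for
$v\in\mathcal V$. The conditions $\varphi_1=\dots=\varphi_{N-r}=0$, $b\ne0$
define a complex manifold, in which $Z\cap\{b\ne0\}$ is open and closed. Call a
point of this manifold \emph{bad} if it has no tangent vector $\xi$ with
\begin{equation}\label{good}
\|\xi\|\le1,\qquad
\operatorname{Re}\bigl(\bar v\,\dd v(\xi)\bigr)\le-|v|^2\quad(v\in\mathcal V).
\end{equation}

The infimum of $\sum_v|v|^2$ over the bad points is positive. Otherwise the
curve selection lemma, applied to the graph of $\mathcal V$, gives a real
analytic arc $x(s)$, bad for $s>0$, along which every $v$ is analytic and
vanishes at $s=0$. But then $\xi=-2s\,x'(s)$ satisfies \eqref{good} for small
$s$.

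By the minimax theorem, a point is bad if and only if there are $c_v\ge0$ and
$c_i'\in\C$ such that
\[
\Bigl\|\sum_vc_v\,\bar v\,\dd v-\sum_ic_i'\,\dd\varphi_i\Bigr\|
<\sum_vc_v|v|^2 .
\]
After clearing denominators, this is a system of moderate polynomial conditions
in $O(N)$ real variables. By Theorem C, the infimum is at least
$\exp(-D^{O(N)}h)$. Hence no point where all $|v|\le1/X$ is bad.

Let $\cK$ be the connected component of $A$ in the subset of $Z\cap\{b\ne0\}$
where $|v|\le|v(A)|$ for all $v\in\mathcal V$. On $\cK$ we have
$|f(x_0)|\le X^{-1/(7\lambda)}$. As $c_0$ is large, $x_0$ stays in a small disc
about $\alpha$ which contains no other root of $f$. This gives (a). A path with
initial velocity as in \eqref{good} decreases every non-zero $|v|$, and the
constraint on $v$ is inactive where $v=0$. This gives (b). If $b\to0$ in $\cK$,
then $x_1\to0$, so all $\ell_i\to0$. Hence $\cK\cup\{o\}$ is compact. Finally,
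$\cK$ is not compact, since by (b) the function $|x_1|$ has no minimum on it.
This proves Claim 3.

\medskip\noindent\emph{Step 4. The functions $\omega_{j,t}$ have moderate
degree.}
Put $T_1=\lceil\exp(D^{c_1N})\rceil$, where $c_1$ is a large absolute constant.
No bound for a degree will depend on $c_1$, so that $c_1$ can be chosen after
all these bounds. We have $2T_1\le T$. Put $\Phi=\beta_{2T_1}$ and
\[
U_t=\frac{\Phi-\beta_t}{\pi_{t+1}}
=\sum_{s=t}^{2T_1-1}\frac{(-1)^s\,\pi_{s+1}/\pi_{t+1}}{Q_sQ_{s+1}}
\qquad(t\le T_1).
\]
Write $\rho=\max_{i\ge1}|x_i|$. If $\rho\le1/(8T_1)$, then
$|Q_s-1|\le(1+\rho)^s-1<1/2$ for $s\le2T_1$, and $|U_t|\le8$. It follows that
$|\pi_t(A)|\ge K_t^{-2}/4$, whence
\begin{equation}\label{close}
|\Phi(A)-\alpha|\le K_{2T_1}^{-2}\le4|\pi_t(A)|X^{-2T_1}\qquad(t\le T_1).
\end{equation}

Call a function \emph{tame} if, for every moderate $m$, it differs from some
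moderate polynomial by at most $\exp(D^{O(N)}h)\rho^m$ on the set $|x_0|\le3H$,
$\rho\le1/X$. We call this polynomial an approximant of order $m$. The
functions $Q_t^{\pm2}$ and $U_t$ have integer Taylor coefficients in
$x_1,\ldots,x_{N-1}$. By Cauchy's inequalities, they and their partial
derivatives are tame, uniformly in $t\le T_1$. The polynomials
$\partial_j\pi_t/\pi_t$ are uniformly moderate. Therefore
\begin{equation}\label{key}
\frac{\partial_j\Phi}{\pi_t}=(-1)^tQ_t^{-2}\omega_{j,t}+F_{j,t},
\end{equation}
where $F_{j,t}=\partial_j(\pi_{t+1}U_t)/\pi_t$ is uniformly tame.

Put $\kappa=\max_j|\partial_j\Phi(A)|$. Let $\tau$ be the least $t<T_1$ with
$|\pi_t(A)|<\kappa$, and let $\tau=T_1$ if there is none.

\begin{claim}
For $t\le\tau$, the restriction of $\omega_{j,t}$ to $Z$ is a quotient of two
moderate polynomials, with implied constants independent of $t$.
\end{claim}

We omit the index $j$. Put $B=Lg$ and $m=20\lambda NB$. The claim is clear for
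$t\le2$. Let $3\le t<\tau-m$, and assume it for smaller indices. By the
definition of $\tau$, the left side of \eqref{key} is at most $X^{-m}$ at $A$.
Hence $|\omega_t(A)-G(A)|\le X^{2-m}$, where $G$ is an approximant of order $m$
to $(-1)^{t+1}Q_t^2F_t$. Let $S$ be given by Claim 1. The rational number
$S(A,\omega_t(A))$ has modulus at most $X^{4-m}$. By Lemma 3, its denominator
is at most $X^{14\lambda NB}$. So it is zero.

By \eqref{rec}, \eqref{three} and the induction hypothesis, $\omega_t=R/V$ on
$Z$, with $R$ and $V\notin I$ moderate. The implied constants are for the
moment larger than in the hypothesis. The moderate polynomial $V^LS(x,R/V)$
vanishes at $A$. By (H),
\[
S(x,\omega_t)=0\quad\text{on }Z.
\]
We now discard $R$ and $V$. Let $a\notin I$ be the leading coefficient of $S$
in $Y$. Cauchy's bound for roots gives $|a\omega_t|\le2\max_i|S_i|$ on $Z$. By
Lemma 2, $Ja\omega_t$ is the restriction of a polynomial of degree at most
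$NB+g$. At a point $z\in Z$ of logarithmic height at most $D^{O(N)}h$ with
$a(z)\Theta(z)\ne0$, the number $\omega_t(z)$ is a root of $S(z,Y)$, so it
satisfies a height bound of the same form. The proof of (L) therefore applies,
and the polynomial can be taken moderate.

The bounds for this new representation depend only on those for $S$ and $Z$,
and not on the induction hypothesis. So the induction goes through with fixed
constants. The remaining indices, at most $m+1$ in number, are reached by
iterating \eqref{rec}. Each iteration multiplies a common denominator by one
variable, so the result is still moderate. This proves Claim 4.

\medskip\noindent\emph{Step 5. We have $\tau<T_1$.}
This is the step which fails for quadratic $\alpha$. Suppose that $\tau=T_1$.
By Claim 4 and \eqref{three}, there is an integer $\Delta=D^{O(N)}$,
independent of $c_1$, with the following property. Let $\Gamma\subset Z$ be an
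irreducible curve of degree at most $D^N$ on which neither $\Theta$ nor any
denominator from Claim 4 vanishes identically. Then $\Delta$ bounds the genus
of $\Gamma$. It also bounds the degrees, as functions on $\Gamma$, of the
coordinates, of $\Theta$, and of the coefficients of all the $\Omega_{j,t}$
with $t\le T_1$.

Let $n$ be a large absolute constant times $N\Delta$. We may assume that
$T_1\ge N^n+n$. By the box principle, there are $0\le s<t\le N^n$ such that
$w_{s+i}=w_{t+i}$ for $1\le i\le n$.

Suppose first that $\Omega_{j,t}=\Omega_{j,s}$ on $Z$ for every $j$. By
\eqref{ric} and \eqref{diff}, the M\"obius map $M_t\circ M_s^{-1}$ is then
constant on $Z$. Its derivative at $\beta_s$ is $M_t'(0)/M_s'(0)$. As $x\to o$,
this tends to $0$ while $\beta_s\to\alpha$, which is impossible. So we may fix
$j$ such that $\Xi=\Omega_{j,t}-\Omega_{j,s}$ is non-zero on $Z$.

Since $Z$ is irreducible over $\C$, the numbers $1,\alpha,\alpha^2$ are
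linearly independent over $\Q(Z)$. Hence $\Xi(M_s^{-1}(\alpha))$ is a non-zero
function on $Z$. Cutting $Z$ by $r-1$ general hyperplanes through $o$, we find
a curve $\Gamma$ as above which contains $o$ and on which this function is
non-zero. Let $\ord$ be the order at a place of $\Gamma$ above $o$. Then
$\ord x_i\ge1$ for $i\ge1$.

For $i\le T_1$ put
\[
\Psi_i=M_i^{-1}(\beta_{T_1})
=w_{i+1}/(1+w_{i+2}/(1+\cdots+w_{T_1-1}/(1+w_{T_1})\cdots)).
\]
This function is regular and zero at $o$. By \eqref{ric},
$\partial_l\Psi_i+\Omega_{l,i}(\Psi_i)$ is the product of
$\omega_{l,T_1}\pi_{T_1}/\pi_i$ by a unit at $o$. Therefore
\begin{equation}\label{almost}
\ord\bigl(\partial_l\Psi_i+\Omega_{l,i}(\Psi_i)\bigr)\ge n-\Delta
\qquad(i\in\{s,t\},\ 1\le l\le r).
\end{equation}
In the local ring of $\C^N$ at $o$, the difference $\Psi_t-\Psi_s$ is divisible
by $w_{s+1}\cdots w_{s+n}$. So is its image under the logarithmic derivation
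$\partial_j$. Subtracting, we get $\ord\Xi(\Psi_s)\ge n-O(\Delta)$. Hence $\Xi$
has a root $\eta$, defined on a cover of $\Gamma$ of degree at most two, with
$\ord(\eta-\Psi_s)\ge n/2-O(\Delta)$. The genus of the cover and the degree of
$\eta$ are $O(\Delta)$. By \eqref{diff} and \eqref{almost}, the differential
\[
\dd\eta+\Theta^{-1}\sum_l\Omega_{l,s}(\eta)\,\dd y_l
\]
has order at least $n/2-O(\Delta)$. It has only $O(N\Delta)$ poles, so it is
zero. By \eqref{ric}, $M_s(\eta)$ is constant. Its value above $o$ is $\alpha$.
Thus $\Xi(M_s^{-1}(\alpha))=0$ on $\Gamma$, a contradiction.

\medskip\noindent\emph{Step 6. Integration.}
We now know that $|\pi_\tau(A)|<\kappa$. Write $\pi=\pi_\tau$. Let
$V\in\Z[x]\setminus I$ be a moderate common denominator of the
$\omega_{j,\tau}$ on $Z$. By \eqref{key}, we have on $Z$
\[
\partial_j\Phi=\pi H_j/V,
\]
where the $H_j$ are tame rational functions, regular at $o$ and at its
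conjugates. Put $b=J\Theta V$. Let $B_0$ and $\cK$ be given by Claim 3, and put
$m=21\lambda NLB_0$.

Let $o'=(\alpha',0,\ldots,0)$ be a conjugate of $o$. Consider an analytic arc
in $Z$ centred at $o'$ and not contained in $\{b=0\}$. As $\Phi(o')=\alpha'$,
formula \eqref{diff} shows that, along this arc,
\[
\ord(\Phi-\alpha')>\ord\dd\Phi\ge\ord\bigl(\pi/(\Theta V)\bigr).
\]
By the valuative criterion, $\Theta V(\Phi-\alpha')/\pi$ is integral over the
local ring of $Z$ at $o'$. By Theorem B, the function
$\psi=b(\Phi-\alpha')/\pi$ belongs to this ring. It satisfies
$\cD_j\psi=bJ\Theta H_j$, where
\[
\cD_jG=\frac{b^2}{\pi}\,\partial_j\Bigl(\frac{\pi G}{b}\Bigr)
=b\,\partial_jG+\Bigl(b\,\frac{\partial_j\pi}{\pi}-\partial_jb\Bigr)G .
\]
The coefficients of $\cD_j$ are moderate, although $\tau$ need not be.

Let $\widetilde H_j$ be an approximant of order $14\lambda m$ to
$bJ\Theta H_j$. By interpolation, choose a complex polynomial $G$ of moderate
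degree which agrees on $Z$, at each $o'$, with the corresponding $\psi$ modulo
the $(14\lambda m+1)$-th power of the maximal ideal. Near each $o'$, the
polynomial $\cD_jG-\widetilde H_j$ is then bounded on $Z$ by a constant times
$\max_i|\ell_i|^{14\lambda m}$. Away from these points, $\max_i|\ell_i|$ is
bounded below. Hence, for some moderate $m'$ and some constant $C$ whose size
is irrelevant,
\[
|\cD_jG-\widetilde H_j|\le C\,|x_1|^{2m}\|u\|^{2m}(1+\|x\|)^{m'}
\quad\text{on }Z\cap\{x_1\ne0\}.
\]
Apply Lemma 2 to the closure in $\C^{2N}$ of the graph of $u$ over $Z$. We use
the polynomials $\varphi_i$ and $x_1u_i-\ell_i^{7\lambda}$, which have the
Jacobian minor $Jx_1^N$. We obtain polynomials $R_j$ of moderate degree such
that
\begin{equation}\label{sys}
Jx_1^N\,(\cD_jG-\widetilde H_j)=x_1^{2m}R_j(x,u)\quad\text{on }Z
\qquad(1\le j\le r).
\end{equation}
After multiplication by a moderate power of $x_1$, this is a linear system of
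the kind considered in (L), whose unknowns are the coefficients of $G$ and of
the $R_j$. From now on, $G$ and the $R_j$ denote a \emph{moderate} solution of
\eqref{sys}.

\medskip\noindent\emph{Step 7. The contradiction.}
We first check that $\tau>7\lambda B_0$. Let $\widetilde\Phi$ be $x_0$ plus a
Taylor polynomial of $\Phi-x_0=w_1U_0$ of sufficiently large moderate degree
$m''$. By \eqref{close} and Cauchy's inequalities, the numbers
$f(\widetilde\Phi(A))$ and $\partial_j(\Phi-\widetilde\Phi)(A)$ have modulus at
most $X^{3-m''}$, while $|f'(\widetilde\Phi(A))|\ge1/X$. Claim 2, applied to
$f(\widetilde\Phi)$ and to the integer $42\lambda^2B_0+2$, gives
$\kappa\le X^{-42\lambda^2B_0}$. Since $X^{-6\lambda\tau}\le|\pi(A)|<\kappa$,
the assertion follows.

By Claim 3(a), we have $|\pi/b|\le|x_1|^{\tau/(7\lambda)-B_0}$ on $\cK$. Hence
the function
\[
\chi=\Phi-\alpha-\pi G/b
\]
tends to $0$ as $x\to o$ in $\cK$. Moreover
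$\partial_j\chi=\pi\,(bJ\Theta H_j-\cD_jG)/b^2$. On $\cK$, moderate polynomials
in $(x,u)$ are bounded by $1/|x_1|$. So there we have
\[
|J|,\ |\Theta|\ge|x_1|^{B_0+1},\qquad
|bJ\Theta H_j-\widetilde H_j|\le|x_1|^{2m-1}.
\]
Together with \eqref{sys} and \eqref{diff}, this gives, on $\cK$ and for
tangent vectors $\xi$ with $\|\xi\|\le1$,
\begin{equation}\label{grad}
|\partial_j\chi|,\ |\dd\chi(\xi)|\le|\pi|\,|x_1|^{2m-5B_0}
\le\tfrac12|\pi x_1^m| .
\end{equation}

The function $|\chi|-|\pi x_1^m|$ is continuous on $\cK\cup\{o\}$ and zero at
$o$. Suppose that its maximum is positive, and follow the path of Claim 3(b)
from a point where it is attained. The initial derivative of $|\pi x_1^m|$ is
at most $-|\pi x_1^m|$. By \eqref{grad}, that of $|\chi|$ is at least
$-|\pi x_1^m|/2$. So the function increases, which is absurd. Thus
$|\chi(A)|\le|\pi(A)|X^{-m}$. With \eqref{close}, this yields
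\[
|G(A)|\le X^{2-m}\le X^{-20\lambda NLB_0}.
\]
On the other hand, take $j$ with $|\partial_j\Phi(A)|=\kappa>|\pi(A)|$. Since
$\cD_jG=b^2(\partial_j\Phi-\partial_j\chi)/\pi$, we get from \eqref{grad} that
$|\cD_jG(A)|\ge|b(A)|^2/2$. By \eqref{liou}, $|b(A)|\ge X^{1-B_0}$. The
definition of $\cD_j$ and the bound for $G(A)$ now give
\[
|\partial_jG(A)|\ge|b(A)|/4\ge X^{-B_0}.
\]
This contradicts Claim 2 and proves the Proposition.
\end{proof}

\begin{proof}[Proof of Theorem 2]
We may take $c_0$ to be an integer. Put $D_0=\Lambda$, $h_0=\log3H$,
$D_{i+1}=\Lambda^{c_0}D_i$ and $h_{i+1}=D_i^{c_0N}h_i$. For $i\le N+1$ we have
\[
D_i^{c_0N}\le(d\lambda)^{O(k^3)},\qquad h_i\le(d\lambda)^{O(k^4)}\log3H .
\]
Let $V_i$ be the zero set of all the integer polynomials which vanish at $A$,
have degree at most $D_i$, and have coefficients of modulus at most
$\exp(h_i)$. Suppose that both inequalities of the theorem fail, with $c$ large
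enough. For $0\le i\le N$, the Proposition then applies to every
$\Q$-irreducible component of $V_i$ through $A$. Hence
$\dim_AV_{i+1}<\dim_AV_i$. This gives $\dim_AV_{N+1}<0$, although
$A\in V_{N+1}$.
\end{proof}

\begin{proof}[Proof of Theorem 1]
Assume that $\alpha$ is algebraic. Its degree is at least three, since $\ba$ is
not eventually periodic. Put $X_n=2^{(m_n-1)/2}$. For large $n$, the words in
(i) satisfy $X_n\le K(W)\le X_n^\lambda$ and $|W|\le\lambda m_n$, with
$\lambda$ independent of $n$.

If $(k_n)$ is unbounded, take a subsequence along which $k_n\to\infty$. By (ii)
and (iii), both inequalities of Theorem 2 eventually fail. If $(k_n)$ is
bounded, two of the first $k_n+1$ triples coincide. So $W_s=W_t$ for some
$s<t\le k_n$, and Bugeaud's theorem gives a contradiction.
\end{proof}

\section{Proof of Theorem 3}

We need a combinatorial lemma. The device of cutting a word at the local minima
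of a random order is borrowed from string algorithms; see \cite{KK}.

\begin{lemma}
Let $\ba$ be not eventually periodic, and let $j,k,n$ be positive integers with
$n\ge100j$ and $p(n)\le kn$. Assume that no factor of length
$\lceil n/2\rceil$ has a period at most $j$. Then $\ba=W_0W_1\cdots$, where
$j\le|W_t|\le2n$ and there are $O(k)$ distinct triples
$(W_t,W_{t+1},W_{t+2})$.
\end{lemma}

\begin{proof}
By averaging over $n/2\le m\le3n/4$, we find $m$ in this range with
\[
p(m+1)-p(m)=O(k),\qquad p(m+20j)-p(m)=O(kj).
\]
Call \emph{windows} the factors $u_i=a_{i+1}\cdots a_{i+m}$, for $i\ge0$. Any
$j+1$ consecutive windows are distinct. A window is \emph{special} if it is
followed in $\ba$ by at least two different letters. Let $\delta(i)$ be the
least $\delta\ge0$ such that $u_{i+\delta}$ is special. It exists because $\ba$
is not eventually periodic. The window $u_i$ determines $\delta(i)$ and
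$u_{i+1},\ldots,u_{i+\delta(i)}$.

There are $O(k)$ special windows. The total number of left extensions of
windows by one letter, in excess of one for each window, is at most
$p(m+1)-p(m)+1$. Going backwards from the special windows, we see that $\delta$
takes each of its values on $O(k)$ windows. Hence $O(kj)$ windows have
$\delta\le13j$. The set $\mathcal F$ of factors of length $m+20j$ which begin
with one of them also has $O(kj)$ elements.

Order the set of windows totally. Say that a position $i\ge j$ is a
\emph{minimum} if $u_i$ is the least of $u_{i-j},\ldots,u_i$ or the least of
$u_i,\ldots,u_{i+j}$. Every interval $[i,i+2j]$ with $i\ge j$ contains a
minimum. For a random order, a given element of $\mathcal F$ has a minimum at
offset $j$ with probability at most $2/(j+1)$. We fix an order for which this
happens for only $O(k)$ elements of $\mathcal F$. We also fix a residue class
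$\mathcal R$ modulo $n$ such that at most $k$ windows have
$\delta\in\mathcal R$.

Mark a position $i\ge j$ if $\delta(i)>12j$ and $\delta(i)\in\mathcal R$, or if
$\delta(i)\le12j$ and $i$ is a minimum. Since $\delta$ decreases by one at each
step until it reaches $0$, every interval $[i,i+n+4j]$ with $i\ge j$ contains a
marked position. Starting from position $0$, cut $\ba$ each time at the first
marked position at distance at least $j$ from the previous cut. The resulting
words have lengths between $j$ and $2n$.

Let $i>0$ be a cut. If $\delta\le12j$ throughout $[i,i+9j]$, then the next
three cuts occur by $i+9j$. Otherwise take $i'\in[i,i+9j]$ with
$\delta(i')>12j$, and put $i^*=i'+\delta(i')-12j$. Then $\delta\le12j$ on
$[i^*,i^*+12j]$, so the next three cuts occur by $i^*+9j$, and $u_{i'}$
determines the windows up to position $i^*+12j$. In both cases, the three words
following $i$ are determined by $u_i,\ldots,u_{i+10j}$.

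If $\delta(i)>12j$, we may take $i'=i$. The three words are then determined by
$u_i$ alone, which has at most $k$ possible values. If $\delta(i)\le12j$, they
are determined by $a_{i-j+1}\cdots a_{i+m+19j}$. This is an element of
$\mathcal F$ with a minimum at offset $j$, so it has $O(k)$ possible values.
\end{proof}

\begin{proof}[Proof of Theorem 3]
Since $\ba$ is not eventually periodic, $p(n)>n$. We may therefore assume that
$n\ge10^6$ and $E(n)\le\sqrt n$. Put $k=\lceil p(n)/n\rceil$ and
$j=\lfloor n/(100E(n))\rfloor$, so that $j\ge\sqrt n/200$. A factor of length
$\lceil n/2\rceil$ with a period at most $j$ would contain a power of exponent
$50E(n)$, which is impossible. So Lemma 4 applies.

Put $X=2^{(j-1)/2}$. The words given by the lemma satisfy
\[
X\le K(W_t)\le(M+1)^{2n}\le X^\lambda
\]
for an integer $\lambda=O(E(n)\log(M+1))$. Theorem 2, with $T$ arbitrarily
large, gives
\[
\sqrt n\le(d\lambda)^{O(k^4)}\log3H .
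\]
Hence $\log n\le c'k^4\log2E(n)$, with $c'$ effectively computable in terms of
$d$, $H$ and $M$. As $k\le2p(n)/n$, the theorem follows.
\end{proof}

\end{document}
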